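\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Vtop}{V^{\mathrm{top}}}

\begin{document}

\title[Mahler functions near the unit circle]{Theorems of Fatou and Picard for Mahler functions, and a measurable density theorem}
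\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary linear Mahler equations at their natural boundary. We prove that the Galois group of a Mahler system over the measurable functions on the unit circle is the stabilizer of the Oseledets flag in its difference Galois group. We then show that the zeros of a Mahler function are counted by a Lyapunov exponent, and we obtain a dichotomy. Either the function is a quotient of two bounded holomorphic functions, or it has nontangential limits almost nowhere and takes every complex value, with at most one exception, infinitely often near every point of the circle. Irrational Mahler series with integer coefficients are always of the second kind.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p\geq2$ be an integer. By a \emph{Mahler function} we mean a meromorphic function $f$ on the open unit disk which satisfies a nontrivial relation
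$$a_0(z)f(z)+a_1(z)f(z^p)+\cdots+a_n(z)f\big(z^{p^n}\big)=0,\qquad a_i\in\C(z).$$
Every formal Laurent series satisfying such a relation defines a Mahler function. In particular, so do the generating series of automatic and regular sequences \cite{AS92,Bec94}. A theorem of Rand\'e \cite{Ran92,BCR13} says that the unit circle is a natural boundary for every Mahler function which is not rational.

This boundary is the main obstacle in the analytic theory of Mahler equations. Poulet \cite{Pou20} gets around it, for regular singular equations, by passing through the fixed point $1$, and obtains an analogue of the density theorem of Schlesinger. The radial behaviour at roots of unity has also been studied, see \cite{BC17,PR} and the references there. Much less is known about the behaviour at a typical point of the circle, or about the values taken near the circle. Mahler already asked about the zeros of $\sum z^{2^k}$. Zannier \cite{Zan20} proved that this series takes every value infinitely often near $1$. His note leaves aside the other boundary points, and it records two questions: whether $\sum(1-|a|)$ diverges over the zeros $a$, and (following Masser) how these zeros are distributed. There are general theorems on the values of series with Hadamard gaps \cite{Fuc67,Mur81}, but most Mahler functions have no such gaps. To our knowledge, no general result on the boundary values or on the value distribution of Mahler functions was available.

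In this paper we treat these problems for all Mahler equations, with no assumption on their singularities. The tool is the linear cocycle that a Mahler system defines over the map $z\mapsto z^p$ of the circle. Such cocycles also occur in the spectral theory of substitutions \cite{BGM19,BS20}.

The paper is organized as follows. Section \ref{sec:prelim} introduces the Lyapunov exponents of a system and the rational hull of an invariant measurable field of subspaces. To a Mahler function $f$ we attach two numbers. The first, $\lambda(f)$, is the top exponent of its minimal equation. The second, $\chi(f)$, is the top exponent of its minimal equation modulo rational functions.

In Section \ref{sec:density}, we determine how much of the Galois group can be seen by measurable functions on the circle.

\medskip
\textbf{Theorem \ref{thm:density}.} \emph{The algebraic hull of the cocycle defined by a Mahler system is the subgroup of its difference Galois group which stabilizes the Oseledets flag.}
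\medskip

This is an archimedean counterpart of Crew's parabolicity conjecture for $F$-isocrystals, proved by D'Addezio \cite{DAd23}. The reduction to a statement about hulls follows the pattern of \cite{DAd23,Tsu23}; see \cite{EFW18} for related results in Teichm\"uller dynamics. Regularity theorems for measurable invariant subbundles, such as those of \cite{KS13}, rest on the invariance principle \cite{Led86,AV10} and require a bunching condition which Mahler systems do not satisfy in general. We apply the invariance principle to a random product of compact operators instead.

In Section \ref{sec:growth}, we prove that $\log|f|$ on a circle of radius $r<1$ differs from the logarithm of an explicit finite product by an error which stays bounded in $L^1$ (Theorem \ref{thm:compare}). The proof uses a doubling index, a device borrowed from the study of nodal sets \cite{DF88}.

In Section \ref{sec:picard}, we deduce that the zeros of $f$, less its poles, are counted by $\lambda(f)$ in every sector (Theorem \ref{thm:count}). A formula of the same kind is known for projective structures on Riemann surfaces \cite{DD17}. Example \ref{ex:two} answers the above questions on $\sum z^{2^k}$. We then prove our main result.

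\medskip
\textbf{Theorems \ref{thm:fatou}, \ref{thm:picard} and \ref{thm:integer}.} \emph{Let $f$ be a Mahler function.}
\begin{enumerate}
\item \emph{If $\chi(f)<0$ and $f$ has finitely many poles, then $f$ is a quotient of two bounded holomorphic functions.}
\item \emph{In all other cases, at almost every point of the unit circle, $f$ maps every Stolz angle onto a dense subset of the sphere. Moreover, for every $c\in\C$ with at most one exception, and for every open arc $J$,}
$$\sum_{f(a)=c,\ a/|a|\in J}(1-|a|)=\infty.$$
\item \emph{If $f$ is irrational and has integer coefficients, then it falls under case} (2). \emph{If these coefficients form an automatic or regular sequence, then $c$ can be exceptional only if $f(z^{p^m})-c=a(z)(f(z)-c)$ for some $m\geq1$ and $a\in\C(z)$.}
\end{enumerate}
\medskip

The Weierstrass series $\sum b^kz^{p^k}$ with $0<|b|<1$ falls under case (1). The Thue--Morse product $\prod(1-z^{2^k})$ omits $0$, so the exception in (2) and (3) does occur.

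\section*{Notations}

We denote by $\DD$ the open unit disk and by $\T$ the unit circle, with its Lebesgue probability measure. Arcs are nonempty. We write $\phi(h)(z)=h(z^p)$, also for vectors and matrices. Vectors carry the Hermitian norm and matrices the operator norm. The letter $C$ denotes positive constants which may change from line to line. We write $O_{L^1}(1)$ for a family of functions which is bounded in $L^1(\T)$.

For $r<1$ close to $1$, let $k(r)$ be the integer $k$ such that $r=\exp(-2\pi yp^{-k})$ with $1/p<y\leq1$. Thus
$$k(r)=\frac1{\log p}\log\frac1{1-r}+O(1).$$
We often use the coordinate $x$ given by $z=e^{2\pi ix}$, and then we write $h(x)$ for $h(e^{2\pi ix})$. We put $\Delta_R=\{x\in\C:|x-\frac12|<R\}$.

A meromorphic function on $\DD$ is of \emph{bounded type} if it is a quotient of two bounded holomorphic functions. A family of points $a\in\DD$ is \emph{Blaschke over} an open set $J\subset\T$ if $\sum_{a/|a|\in J}(1-|a|)<\infty$. Zeros and poles are counted with multiplicity. The results that we quote are stated in Appendix \ref{sec:appendix}.

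\section{Preliminary Results}\label{sec:prelim}

\subsection{Lyapunov exponents of a Mahler system}

Consider a system $\phi(Y)=AY$ with $A\in\GL_n(\C(z))$. We put
$$B=A^{-1},\qquad B_k=B\,\phi(B)\cdots\phi^{k-1}(B),\qquad A_k=B_k^{-1},\qquad \kappa=\log(\|A\|\,\|B\|),$$
so that $Y=B_k\,\phi^k(Y)$. The functions $\log\|A\|$, $\log\|B\|$ and $\kappa$ belong to $L^s(\T)$ for all $s<\infty$. By the theorem of Oseledets, the limit
$$\Lambda(z)=\lim_{k\to\infty}\big(A_k(z)^*A_k(z)\big)^{1/2k}$$
exists almost everywhere on $\T$ and has constant eigenvalues $e^{-\lambda_1}\leq\cdots\leq e^{-\lambda_n}$. We call $\lambda_1\geq\cdots\geq\lambda_n$ the \emph{exponents} of the system. They are the growth rates of the singular values of $B_k$. The \emph{Oseledets flag} consists of the spaces
$$V^\lambda(z)=\Big\{y\in\C^n:\limsup\tfrac1k\log\|A_k(z)y\|\leq-\lambda\Big\}.$$
The space $V^\lambda(z)$ is the sum of the eigenspaces of $\Lambda(z)$ with eigenvalue at most $e^{-\lambda}$. We write $\Vtop=V^{\lambda_1}$.

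A \emph{tensor construction} is a representation $\rho$ of $\GL_n$ obtained from the standard one by direct sums, tensor products and duals. We shall use the following standard facts, see \cite{Via14}.
\begin{itemize}
\item We have $\lambda_1=\inf_k\frac1k\int_\T\log\|B_k\|$ and $\sum\lambda_i=\int_\T\log|\det B|$.
\item The exponents are invariant under rational gauge transformations. Those of a block triangular system are those of its diagonal blocks. Multiplying $B$ by $q\in\C(z)^*$ adds $\int_\T\log|q|$ to the exponents and does not change the flag.
\item The limit matrix of $\rho(A)$ is $\rho(\Lambda)$. In particular, for almost all $z$ and every nonzero row vector $\eta$, the sequence $\frac1k\log\|\eta B_k(z)\|$ converges. Its limit is $\lambda_1$ if $\eta$ does not vanish on $\Vtop(z)$, and is smaller otherwise.
\end{itemize}

\begin{defin}
A \emph{subsystem} is a subspace $W\subset\C(z)^n$ such that $AW$ is spanned by $\phi(W)$. We view it as a rational map $z\mapsto W(z)$ to a Grassmannian. An \emph{invariant field} is a measurable family $L(z)$, $z\in\T$, of subspaces of $\C^n$ such that $A(z)L(z)=L(z^p)$ almost everywhere.
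\end{defin}

A choice of basis turns a subsystem into a Mahler system. By ergodicity, an invariant field has constant dimension almost everywhere. Subsystems and the $V^\lambda$ are invariant fields.

\subsection{Spaces of Mahler functions}

A \emph{Mahler space} is a finite dimensional $\C(z)$-vector space $\cM$ of meromorphic functions on $\DD$ which is stable under $\phi$. Let $F$ be a column vector whose entries form a basis of $\cM$. Averaging over the $p$-th roots of unity shows that $\phi$ preserves linear independence over $\C(z)$. Hence $\phi(F)=AF$ with $A\in\GL_n(\C(z))$. The exponents of $\cM$ are those of this system. Each element of $\cM$ is $\ell F$ for a unique rational row vector $\ell$. If $W$ is a subsystem, the functions $\ell F$ with $\ell W=0$ form a Mahler subspace of $\cM$, which is proper if $W\neq0$.

\begin{defin}
Let $f\neq0$ be a Mahler function and let $\cM(f)$ be the Mahler space spanned by the $\phi^i(f)$, $i\geq0$. We denote its top exponent by $\lambda(f)$. In a basis of $\cM(f)+\C(z)$ whose first element is $1$, we have
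\begin{equation}\label{eq:block}
B=\begin{pmatrix}1&0\\ b&B'\end{pmatrix}.
\end{equation}
We denote by $\chi(f)$ the top exponent of the block $B'$. If $f$ is rational, we put $\chi(f)=-\infty$.
\end{defin}

\begin{lem}\label{lem:shift}
Let $f$ be an irrational Mahler function. Then $\lambda(f-c)=\max(\chi(f),0)$ for all $c\in\C$ with at most one exception. There is no exception if $\chi(f)\geq0$.
\end{lem}

\begin{proof}
The space $\cM(f-c)$ is either $\cM(f)+\C(z)$ or a complement of $\C(z)$ in it. So $\lambda(f-c)$ is $\max(\chi(f),0)$ or $\chi(f)$. If it were negative for two values $c\neq c'$, all the exponents of $\cM(f-c)+\cM(f-c')$ would be negative. This is impossible since that space contains $1$.
\end{proof}

\subsection{Rational hulls}

\begin{lem}\label{lem:gaga}
Let $W$ be a holomorphic map from $\C^*$ to the Grassmannian of $d$-planes of $\C^n$, with $A(z)W(z)=W(z^p)$ outside a finite set. Then $W$ is a subsystem.
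\end{lem}

\begin{proof}
Line bundles on $\C^*$ are trivial, so $W$ has a nowhere vanishing holomorphic Pl\"ucker vector $y$. If $\widehat A$ is a polynomial matrix proportional to $\wedge^dA$, then $\widehat Ay=h\,\phi(y)$ with $h\neq0$ holomorphic on $\C^*$. Let $u(s)$ be the mean of $\log\|y\|$ on $|z|=e^s$. The mean of $\log|h|$ is convex in $s$, hence at least $-C(1+|s|)$. Therefore $u(ps)\leq u(s)+C(1+|s|)$, and iteration gives $u(s)\leq C'(1+|s|)$. By Jensen's formula, every nonzero linear combination of the entries of $y$ has at most $2C'$ zeros. By the great Picard theorem, the quotients of these entries have no essential singularity at $0$ or $\infty$. So they are rational.
\end{proof}

\begin{prop}\label{prop:hull}
\begin{enumerate}
\item Let $L$ be an invariant field. There is a subsystem $W$, called the \emph{hull} of $L$, which contains $L$ almost everywhere and has the following property. If a row vector $\xi(x)$, holomorphic on a disk centred on $\R$, vanishes on $L(x)$ for a set of real $x$ of positive measure, then $\xi W=0$.
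\item Let $F$ be a basis of a Mahler space. If a row vector $\xi(x)$, holomorphic on a disk centred on $\R$, satisfies $\xi F=0$ on the upper half of this disk, then $\xi=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A \emph{patch} is a holomorphic map $W$ from a disk centred on $\R$ to a Grassmannian of $\C^n$, such that the set $S_W$ of real $x$ with $L(x)\subset W(x)$ has positive measure. The constant map $\C^n$ is a patch. We consider the patches of least dimension.

In one variable, meromorphic families of subspaces extend holomorphically. Hence, if $\xi L=0$ on a subset of $S_W$ of positive measure, then $\xi W=0$, since otherwise $W\cap\ker\xi$ would give a smaller patch. For the same reason, two minimal patches agree on their common domain as soon as $S_W\cap S_{W'}$ has positive measure.

If $W$ is a minimal patch, so are $W(x\pm1)$ and $A(x/p)W(x/p)$. Up to null sets, the corresponding sets are $S_W\mp1$ and $pS_W$. Dilate repeatedly, and translate so that the image of a density point of $S_W$ stays in $[0,1]$. We get minimal patches $W_k$ whose disks exhaust $\C$, and such that the measure of $[-R,R]\setminus S_{W_k}$ tends to $0$ for each $R$. For large $k$ they glue to a map $W$ on $\C$ which contains $L$ almost everywhere. By the uniqueness property, $W(x+1)=W(x)$ and $W(px)=A(x)W(x)$. Lemma \ref{lem:gaga} shows that $W$ is a subsystem.

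(2) We argue in the same way, calling $W$ a patch if $F(x)\in W(x)$ on the upper half of its disk, away from the poles of $F$. Two minimal patches now agree whenever their disks meet. We obtain a subsystem $W$ containing $F$ such that $\xi W=0$. The entries of $F$ are linearly independent over $\C(z)$, so $W=\C(z)^n$.
\end{proof}

\subsection{Renormalization operators}\label{sec:renorm}

Assume that the entries of $B$ are Laurent polynomials, so that $B(x)$ is entire. For $0\leq j<p$ and a holomorphic row vector $\xi$, put
$$g_j(x)=\frac{x+j}p,\qquad(\cL_j\xi)(x)=\xi(g_jx)B(g_jx).$$
For a word $w=(j_1,\dots,j_k)$, put $g_w=g_{j_1}\circ\cdots\circ g_{j_k}$ and $\cL_w=\cL_{j_k}\cdots\cL_{j_1}$. If $\phi(F)=AF$, then
\begin{equation}\label{eq:renorm}
\cL_w\xi=(\xi B_k)\circ g_w,\qquad(\cL_w\xi)F=(\xi F)\circ g_w.
\end{equation}
For $k\geq1$ we have $g_w(\Delta_4)\subset\Delta_{9/4}$. The intervals $g_w([0,1])$ subdivide $[0,1]$ into $p^k$ equal parts. We write $\E_k$ for the average over the words of length $k$.

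\section{A Measurable Density Theorem}\label{sec:density}

\subsection{Invariant line fields}\label{sec:lines}

We keep the assumption of Section \ref{sec:renorm}. Let $H$ be the Hilbert space of square integrable holomorphic row vectors on $\Delta_4$. The operators $\cL_j$ are compact on $H$, and so are their transposes $\cL_j'$ on the dual $H'$. For $x\in[0,1]$ and $y\in\C^n$, define $e_{x,y}\in H'$ by $e_{x,y}(\xi)=\xi(x)y$. Then
\begin{equation}\label{eq:eval}
C^{-1}\|y\|\leq\|e_{x,y}\|\leq C\|y\|,\qquad\cL_j'e_{x,y}=e_{g_jx,\,B(g_jx)y}.
\end{equation}

Let $\Omega$ be the space of sequences $\omega=(\omega_1,\omega_2,\dots)$ of digits, with the uniform product measure and the shift $\tau$. The baker's map $\theta(\omega,x)=(\tau\omega,g_{\omega_1}x)$ of $\Omega\times[0,1]$ is invertible and ergodic. Put
$$K_k(\omega)=\cL'_{\omega_k}\cdots\cL'_{\omega_1},\qquad x_k=g_{\omega_k}\cdots g_{\omega_1}x,\qquad\mu=\lim\tfrac1k\,\E_k\log\|\cL_w\|.$$
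By \eqref{eq:eval}, $\|K_k(\omega)e_{x,y}\|$ is comparable with $\|B_k(x_k)y\|$. The point $x_k$ is uniformly distributed, so the cocycle $B_k(x_k)$ over $\theta$ has exponents $\lambda_1,\dots,\lambda_n$. In particular $\mu\geq\lambda_1$, and Theorem \ref{thm:met} applies to $K_k$ over $\theta$.

The space $H_-(\omega)\subset H'$ of vectors with growth rate less than $\mu$ depends only on $\omega$. It is closed, of finite codimension $d\geq1$. Let $E(\omega)\subset H$ be its annihilator. We have
\begin{equation}\label{eq:fast}
\lim\tfrac1k\log\|B_k(x_k)y\|=\mu\iff\xi(x)y\neq0\text{ for some }\xi\in E(\omega).
\end{equation}
For almost all $(\omega,x)$, some $y$ satisfies the condition on the right. This proves:

\begin{lem}\label{lem:mu}
We have $\lim\frac1k\E_k\log\|\cL_w\|=\lambda_1$.
\end{lem}

\begin{thm}\label{thm:line}
Let $A\in\GL_n(\C(z))$ and let $L$ be an invariant line field. Then the top exponent of the hull of $L$ is simple, and $L$ is the space $\Vtop$ of this hull.
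\end{thm}

\begin{proof}
We restrict the system to the hull and multiply $B$ by a scalar. Thus we may assume that the hull is $\C(z)^n$ and that $B$ is polynomial. We first show that $d=1$.

The operators $K_k$ induce an invertible cocycle over $\tau$ on the spaces $Q(\omega)=H'/H_-(\omega)$, which we identify measurably and isometrically with $\C^d$. Since the projections in Theorem \ref{thm:met} are tempered, all its exponents equal $\mu$. Its generator is bounded, and the mean of the logarithm of the modulus of its determinant is $d\mu>-\infty$. So the logarithm of the norm of its inverse is integrable.

By Proposition \ref{prop:hull}, a nonzero $\xi\in H$ satisfies $\xi(x)L(x)\neq0$ for almost all $x$. Hence the $e_{x,y}$ with $y\in L(x)$ span a line $\Psi_\omega(x)$ of $Q(\omega)$, for almost all $(\omega,x)$. By \eqref{eq:eval},
$$K_k(\omega)\Psi_\omega(x)=\Psi_{\tau^k\omega}(x_k).$$
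Let $\nu_\omega$ be the law of $\Psi_\omega$ on $[0,1]$. As $\theta$ preserves the measure, the $\nu_\omega$ are the conditional measures of an invariant measure of the projective cocycle over $\tau$. Ledrappier's Theorem \ref{thm:led} gives $\nu_{\tau^k\omega}=K_k(\omega)_*\nu_\omega$. The right-hand side is the law of $\Psi_{\tau^k\omega}$ on the interval $g_{\omega_k}\cdots g_{\omega_1}([0,1])$.

The first $k$ digits of $\omega$ are independent of $\tau^k\omega$. So, for almost all $\omega$, the map $\Psi_\omega$ has the same law on all the intervals $g_w([0,1])$. By the Lebesgue density theorem, $\Psi_\omega$ is almost everywhere constant. If $d\geq2$, some nonzero $\xi\in E(\omega)$ annihilates this constant line. Then $\xi L=0$ almost everywhere, a contradiction.

So $E(\omega)$ is spanned by a single vector $\xi_\omega$. By \eqref{eq:fast}, the vectors with growth rate less than $\lambda_1$ form the hyperplane $\ker\xi_\omega(x)$. Hence $\lambda_1$ is simple. This hyperplane does not contain $L(x)$. By the ergodic theorem, $\lambda_1$ is therefore the mean of the logarithm of the norm of $B(z):L(z^p)\to L(z)$. Applying the ergodic theorem to $z\mapsto z^p$, we see that $A_k(z)$ has growth rate $-\lambda_1$ on $L(z)$. This means that $L=\Vtop$.
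\end{proof}

\begin{cor}\label{cor:equal}
If all the exponents of a system are equal, every invariant field agrees almost everywhere with a subsystem.
\end{cor}

\begin{proof}
Let $L$ be an invariant field of dimension $d$. All the exponents of the hull of $\wedge^dL$ are equal, and the top one is simple. So this hull has dimension $1$.
\end{proof}

\subsection{The algebraic hull}

Mahler systems over $\C(z)$ form a neutral Tannakian category \cite{Pou20}. The subcategory generated by $A$ consists of the quotients $W/W'$ of subsystems of the $\rho(A)$.

Let $z\in\T$ have an infinite forward orbit which avoids the poles of $A$ and $B$. This excludes a countable set. A morphism of our subcategory is a rational map between vector bundles, so it has a pole or drops rank at only finitely many points. If $z$ were such a point, so would be $z^p,z^{p^2},\dots$, which is impossible. Hence $W/W'\mapsto W(z)/W'(z)$ is a fibre functor. Its automorphism group $G_z\subset\GL_n(\C)$ is the difference Galois group of the system.

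\begin{notat}
For almost all $z\in\T$, we denote by $P_z$ the subgroup of $G_z$ which stabilizes all the spaces $V^\lambda(z)$.
\end{notat}

\begin{thm}\label{thm:density}
Let $A\in\GL_n(\C(z))$. Every invariant field of every tensor construction $\rho(A)$ is stable under $\rho(P_z)$ for almost all $z$. Conversely, $P_z$ is the common stabilizer in $\GL_n(\C)$ of finitely many such fields. In other words, $P_z$ is the algebraic hull of the cocycle $A$ over $\T$.
\end{thm}

\begin{proof}
A matrix $\gamma$ stabilizes the Oseledets flag if and only if $\Lambda^k\gamma\Lambda^{-k}$ is bounded for $k\geq0$. This condition passes from $\gamma^{\pm1}$ to $\rho(\gamma)$. So $\rho(P_z)$ stabilizes the Oseledets flag of $\rho(A)$. It also stabilizes the fibre of every subsystem, because $P_z\subset G_z$. By Theorem \ref{thm:line}, an invariant line field is the intersection of a subsystem with a member of the Oseledets flag. Hence it is stable. For a field $L$ of dimension $d$, we apply this to the line $\wedge^dL$ in $\rho^{\otimes d}$.

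By Chevalley's theorem, $G_z$ is the stabilizer of $W(z)$ for a subsystem $W$ of some tensor construction. The same $W$ works for all $z$, as the fibre functors are isomorphic. Thus $P_z$ is the stabilizer of $W(z)$ and of the $V^\lambda(z)$.
\end{proof}

\begin{cor}
If the Galois group of $A$ is reductive, every measurable solution $v:\T\to\C^n$ of $\phi(v)=Av$ agrees almost everywhere with a rational one. In particular, two systems with reductive Galois groups which are measurably equivalent on $\T$ are equivalent over $\C(z)$.
\end{cor}

\begin{proof}
By Poincar\'e recurrence, a nonzero measurable solution has growth rate $0$ under $A_k$. Let $W$ be the hull of the line spanned by $(v,1)$ in $A\oplus1$. Its top exponent is $0$ and is simple. By semisimplicity, $W$ is the direct sum of a subsystem $W_0$ of $A$ and of the line spanned by $(v_0,1)$, where $v_0$ is a rational solution. The exponents of $W_0$ are negative. As $v-v_0$ is a measurable solution with values in $W_0$, it vanishes. For the second assertion, apply the first to the internal Hom of the two systems, which is semisimple.
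\end{proof}

The Weierstrass series shows that reductivity cannot be dropped.

\section{Growth Near the Unit Circle}\label{sec:growth}

\subsection{The doubling index}

In this subsection, the entries of $B$ are Laurent polynomials. For a nonzero entire row vector $\xi$, put
$$S(\xi)=\sup_{\Delta_4}\log\|\xi\|,\qquad I(\xi)=\int_0^1\log\|\xi(x)\|\,dx,\qquad D(\xi)=S(\xi)-I(\xi).$$
For each $D_0$, the vectors with $S(\xi)=0$ and $D(\xi)\leq D_0$ form a normal family on $\Delta_4$, and $0$ is not in its closure. We denote this family by $\mathcal K(D_0)$.

\begin{lem}\label{lem:doubling}
For each $s\geq1$ there are $C_s>0$ and $\beta_s\in(0,1)$ such that, for all $\xi$ and all $k\geq0$,
$$\big\|S(\xi)-\log\|\xi\|\big\|_{L^s([0,1])}\leq C_sD(\xi),\qquad\E_k\,D(\cL_w\xi)^s\leq C_s\big(\beta_s^kD(\xi)^s+1\big).$$
\end{lem}

\begin{proof}
Write $D=D(\xi)$. The function $u=\log\|\xi\|-S(\xi)$ is subharmonic and nonpositive on $\Delta_4$, and it is at least $-D$ at some point of $[0,1]$. The Poisson--Jensen formula and Harnack's inequality give
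$$u(x)=h(x)+\int_{\Delta_3}\log|x-a|\,d\nu(a),$$
where $\nu$ is a positive measure of mass at most $CD$, and $h$ is harmonic on $\Delta_3$ with $|h|+|\nabla h|\leq CD$ on $\Delta_{5/2}$. The first inequality follows.

The functional $\operatorname{osc}(u)=\sup_{\Delta_4}u-\int_0^1u$ is subadditive and vanishes on constants. Moreover $\operatorname{osc}(\log|x-b|)\leq C/(1+|b|)$. When $w$ runs over the words of length $m\geq1$, the points $g_w^{-1}(a)$ are $p^m$ consecutive integer translates of one point. Hence $\sum_w\operatorname{osc}(\log|g_wx-a|)\leq Cm$. We also have $\operatorname{osc}(h\circ g_w)\leq CDp^{-m}$. Therefore
$$\sum_wD(\xi\circ g_w)\leq CmD,$$
with $C$ independent of $m$. From $\|\xi\|/\|A_m\|\leq\|\xi B_m\|\leq\|\xi\|\,\|B_m\|$ we get $D(\cL_w\xi)\leq D(\xi\circ g_w)+C(m)$. Consequently
$$\E_m\,D(\cL_w\xi)^s\leq2^sp^{-m}(CmD)^s+2^sC(m)^s.$$
We choose $m$ with $(2Cm)^sp^{-m}\leq1/2$ and iterate. The same inequality for shorter words takes care of the remainder of $k$ modulo $m$.
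\end{proof}

The next lemma is a quantitative form of Proposition \ref{prop:hull}(2).

\begin{lem}\label{lem:quant}
Let $F$ be a basis of a Mahler space whose matrix $B$ has Laurent polynomial entries. There is $C$ such that, for all $\xi$ and all $y\in[1/p,1]$,
$$\int_0^1\Big|\log|(\xi F)(x+iy)|-S(\xi)\Big|\,dx\leq C(1+D(\xi))^C.$$
\end{lem}

\begin{proof}
The relation $F=B_k\phi^k(F)$ shows that $F(x)$ is holomorphic for $\operatorname{Im}x>0$, and that $\|F(x)\|\leq C(\operatorname{Im}x)^{-C}$ for $0<\operatorname{Im}x\leq4$. We may assume that $S(\xi)=0$. Write $D=D(\xi)$.

By Lemma \ref{lem:doubling}, there is $m$ with $1\leq m\leq C\log(2+D)$ and $\E_mD(\cL_w\xi)\leq2C_1$. We have $I(\cL_w\xi)\leq Cm$ for each word of length $m$, and
$$\E_mI(\cL_w\xi)=\int_0^1\log\|\xi B_m\|\geq-D-Cm.$$
Markov's inequality, used twice, gives a word $w$ such that
$$D(\cL_w\xi)\leq6C_1,\qquad S(\cL_w\xi)\geq I(\cL_w\xi)\geq-C(D+m).$$
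By Proposition \ref{prop:hull}(2) and compactness, the maximum of $|\eta F|$ on $[0,1]+i$ has a positive lower bound for $\eta\in\mathcal K(6C_1)$. By \eqref{eq:renorm}, there is thus a point $x_0\in[0,1]+ip^{-m}$ with $\log|(\xi F)(x_0)|\geq-C(D+m)$.

For a suitable $C$, the function $u=Cm-\log|\xi F|$ is nonnegative and superharmonic on $\Delta_4\cap\{\operatorname{Im}x>p^{-m}/2\}$, and $u(x_0)\leq C(D+m)$. We now move away from the real axis. Suppose that $x_j$ has imaginary part $y_j<1$. The mean of $u$ on the disk of centre $x_j$ and radius $y_j/2$ is at most $u(x_j)$. So the disk of centre $x_j+3iy_j/8$ and radius $y_j/8$ contains a point $x_{j+1}$ with $u(x_{j+1})\leq16u(x_j)$. Since $y_{j+1}\geq5y_j/4$, after $O(m)$ steps we reach a point $x_*\in\Delta_2$ with $\operatorname{Im}x_*\geq1$ and $u(x_*)\leq C(1+D)^C$.

Finally, we use the Riesz representation of $u$ on the fixed domain $\Delta_4\cap\{\operatorname{Im}x>1/(2p)\}$. The logarithmic kernel is uniformly integrable on segments, so this and Harnack's inequality give $\int_0^1u(x+iy)\,dx\leq Cu(x_*)$. The lemma follows.
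\end{proof}

\subsection{Comparison with the cocycle}

From now on, $B$ is arbitrary.

\begin{thm}\label{thm:compare}
Let $F$ be a basis of a Mahler space and let $f=\ell F$ be a nonzero element of this space. As $r\to1$,
$$\log|f(rz)|=\log\|\ell(z)B_{k(r)}(z)\|+O_{L^1}(1).$$
\end{thm}

\begin{proof}
For $q\in\C(z)^*$ we have $\log|q(rz)|=O_{L^1}(1)$, so we may assume that $\ell$ is polynomial. Suppose first that $B$ has Laurent polynomial entries. Write $r=\exp(-2\pi yp^{-k})$ with $k=k(r)$. By \eqref{eq:renorm}, the $L^1$ norm of the difference is
$$\E_k\int_0^1\Big|\log|((\cL_w\ell)F)(x+iy)|-\log\|(\cL_w\ell)(x)\|\Big|\,dx.$$
We compare both logarithms with $S(\cL_w\ell)$. By Lemma \ref{lem:quant}, this norm is at most $C\,\E_k(1+D(\cL_w\ell))^C$. It is bounded by Lemma \ref{lem:doubling}.

In general, we remove the denominators by an infinite product, as in \cite{Dum93}. Choose a polynomial $q$ with $q(0)=1$ such that $qB$ has Laurent polynomial entries. Put $\Pi=\prod_{j\geq0}\phi^j(q)$. Then $\Pi F=qB\,\phi(\Pi F)$ and $\Pi=q\,\phi(\Pi)$. We apply the first case to $\Pi f$ and to $\Pi$, and we subtract.
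\end{proof}

\subsection{Large deviations}

Let $\mathcal T$ be the transfer operator, $(\mathcal Th)(z)=\frac1p\sum_{t^p=z}h(t)$. We say that a sequence of subsets of $\T$, indexed by $k$, is \emph{negligible} if their measures are $O(k^{-s})$ for every $s$.

\begin{lem}\label{lem:upper}
Let $\varepsilon>0$.
\begin{enumerate}
\item For $q\in\C(z)^*$, the sets where $\big|\sum_{j<k}\log|\phi^j(q)|-k\int_\T\log|q|\big|>\varepsilon k$ are negligible.
\item The sets where $\log\|B_k\|>k(\lambda_1+\varepsilon)$ are negligible.
\item For $\psi\in C^1(\T)$, we have $\int_\T\psi\log\|B_k\|=\int_\T\psi\cdot\int_\T\log\|B_k\|+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $h=\log|q|-\int\log|q|$. Since $\mathcal T^j\log|z-a|=p^{-j}\log|z-a^{p^j}|$, the series $u=\sum_{j\geq1}\mathcal T^jh$ converges in every $L^s$. The function $h'=h+u-\phi(u)$ satisfies $\mathcal Th'=0$. So the $\phi^j(h')$ are martingale differences in reverse order, and Theorem \ref{thm:burk} gives the result.

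(2) By (1), we may assume that $B$ is polynomial. By Lemma \ref{lem:mu}, there is $m$ with $\E_m\log\|\cL_w\|\leq m(\lambda_1+\varepsilon/2)$. We have $\|B_k\|\leq C\|\cL_w\|$ on $g_w([0,1])$. Cutting $w$ into blocks of length $m$ bounds $\log\|\cL_w\|$ by a sum of independent bounded variables. We conclude by Theorem \ref{thm:burk}.

(3) We have $\log\|B_k\|=\sum_{j<k}\phi^j(u_{k-j})$, where the functions $u_i=\log\|B_i\|-\log\|\phi(B_{i-1})\|$ are bounded in $L^1$. It remains to note that $\int\psi\,\phi^j(u)=\int(\mathcal T^j\psi)u$, and that $\mathcal T^j\psi=\int\psi+O(p^{-j})$ uniformly.
\end{proof}

The proof of the next result adapts a method which is classical for products of independent random matrices, see \cite{BQ16}.

\begin{prop}\label{prop:gap}
Assume that $\lambda_1$ is simple. Let $\eta$ be a rational row vector which is nonzero on $\Vtop$ over a set of positive measure. Then
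$$\log\|\eta B_k\|=\log\|B_k\|+O_{L^1}(1).$$
\end{prop}

\begin{proof}
\emph{Step 1: for each $\varepsilon>0$, the sets where $\log\|\eta B_k\|<k(\lambda_1-\varepsilon)$ are negligible.}

For this step we may restrict the system to the hull of $\Vtop$. By Lemma \ref{lem:upper}(1), we may then assume that $B$ and $\eta$ are polynomial. Let $v(z)$ be a measurable unit vector in $\Vtop(z)$ and put $\sigma_m=\log\|B_m\phi^m(v)\|$, so that $\int\sigma_m=m\lambda_1$. For every $\xi$,
\begin{equation}\label{eq:twobounds}
\log\frac{\|\xi B_m\|}{\|\xi\|}-\sigma_m\geq\max\Big(\log\frac{|\xi v|}{\|\xi\|},\ -\sum_{j<m}\phi^j(\kappa)\Big).
\end{equation}
Put $c_0=\int\kappa$, and choose $D_0>0$ with $2c_0C_1/D_0\leq\varepsilon$, where $C_1$ comes from Lemma \ref{lem:doubling}. By Proposition \ref{prop:hull}(1) and compactness, the measure of $\{x\in[0,1]:|\xi v|<\delta\}$ tends to $0$ with $\delta$, uniformly for $\xi\in\mathcal K(D_0)$. We integrate \eqref{eq:twobounds}, using the second bound and the Cauchy--Schwarz inequality on this set, and the first bound elsewhere. When $D(\xi)>D_0$, we use only the second bound. For a large enough $m$, which we now fix, we obtain for all $\xi$
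$$\E_mI(\cL_w\xi)-I(\xi)\geq m\Big(\lambda_1-\varepsilon-\frac{c_0D(\xi)}{D_0}\Big),\qquad\E_mD(\cL_w\xi)\leq\frac{D(\xi)}2+C_1.$$
Hence $Z=I-2mc_0D/D_0$ satisfies $\E_mZ(\cL_w\xi)-Z(\xi)\geq m(\lambda_1-2\varepsilon)$.

Consider the Markov chain $\xi_0=\eta$, $\xi_{i+1}=\cL_{w_i}\xi_i$, where the $w_i$ are independent uniform words of length $m$. We have $|I(\cL_w\xi)-I(\xi)|\leq C(m)(1+D(\xi))$. By Lemma \ref{lem:doubling}, the increments of $Z(\xi_i)$ are therefore bounded in every $L^s$. Theorem \ref{thm:burk} shows that
$$I(\xi_i)\geq Z(\xi_i)\geq im(\lambda_1-3\varepsilon)$$
outside an event of probability $O(i^{-s})$, for every $s$. If $x$ is uniform in $[0,1]$, then $\|\xi_i(x)\|$ has the law of $\|\eta B_{im}\|$. Moreover $\log\|\xi_i(x)\|-I(\xi_i)$ is bounded in every $L^s$, by Lemma \ref{lem:doubling}. So is $\log\|\eta B_k\|-\log\|\eta B_{im}\|$ for $im\leq k<(i+1)m$. As $\varepsilon$ is arbitrary, Step 1 follows.

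\emph{Step 2.} We return to the original system, and we may assume that $n\geq2$. Take $6\varepsilon<\lambda_1-\lambda_2$. By Step 1 and Lemma \ref{lem:upper}(2), outside negligible sets we have
$$\|\eta B_k\|\geq e^{k(\lambda_1-\varepsilon)},\quad\|\wedge^2B_k\|\leq e^{k(\lambda_1+\lambda_2+\varepsilon)},\quad\|\eta\|\leq e^{\varepsilon k},\quad\phi^k(\kappa)\leq\varepsilon k.$$
Let $u=\eta B_k/\|\eta B_k\|$ and write $B_k=(B_ku^*)u+R$. Then
$$\frac{\|R\|}{\|B_k\|}\leq\frac{\|\eta\|^2\,\|\wedge^2B_k\|}{\|\eta B_k\|^2}\leq e^{k(\lambda_2-\lambda_1+5\varepsilon)}.$$
Since $\|u\,\phi^k(B)\|\geq e^{-\varepsilon k}\|\phi^k(B)\|$, it follows that
$$\frac{\|B_{k+1}\|}{\|B_k\|}=\frac{\|\eta B_{k+1}\|}{\|\eta B_k\|}\Big(1+O\big(e^{k(\lambda_2-\lambda_1+6\varepsilon)}\big)\Big).$$
So the increments of $\log(\|B_k\|/\|\eta B_k\|)$ are exponentially small outside negligible sets. Everywhere, they are bounded in absolute value by $\phi^k(\kappa)$. By the Cauchy--Schwarz inequality, they are summable in $L^1$.
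\end{proof}

\section{Mahler Analogues of the Theorems of Fatou and Picard}\label{sec:picard}

\subsection{Counting the values}

For $c\in\C\cup\{\infty\}$ and $\psi\in C^2(\T)$, we use the weighted counting function
$$N_\psi(r,c)=\sum_{f(a)=c,\ 0<|a|<r}\psi\Big(\frac a{|a|}\Big)\log\frac r{|a|}.$$

\begin{thm}\label{thm:count}
Let $f\neq0$ be a Mahler function. As $r\to1$, the function $\log|f(rz)|/k(r)$ tends to $\lambda(f)$ in $L^1(\T)$, and
$$N_\psi(r,0)-N_\psi(r,\infty)=\int_\T\psi(z)\log|f(rz)|+O(1)=\Big(\lambda(f)\int_\T\psi+o(1)\Big)k(r).$$
\end{thm}

\begin{proof}
Let $F$ be a basis of $\cM(f)$ and write $f=\ell F$. Since $f$ generates $\cM(f)$, the row $\ell$ vanishes on no nonzero subsystem. By Proposition \ref{prop:hull}(1), it is nonzero on $\Vtop$ almost everywhere. Hence $\frac1k\log\|\ell B_k\|$ tends to $\lambda(f)$ almost everywhere. This sequence is bounded in $L^2$, so it converges in $L^1$. Theorem \ref{thm:compare} gives the first assertion.

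Put $u(s,t)=\log|f(e^{s+it})|$. The Laplacian of $u$ is $2\pi$ times the divisor of $f$. So, in the sense of distributions,
$$\frac{d^2}{ds^2}\int_0^{2\pi}\psi u\,\frac{dt}{2\pi}=\sum_a\operatorname{ord}_a(f)\,\psi\Big(\frac a{|a|}\Big)\delta_{\log|a|}-\int_0^{2\pi}\psi''u\,\frac{dt}{2\pi}.$$
The last term is $O(\log(1/|s|))$, which is integrable at $s=0$. We integrate twice.
\end{proof}

Together with Lemma \ref{lem:shift}, this counts the solutions of $f=c$ for every $c$. When the exponent vanishes, Theorem \ref{thm:compare} gives more precise information.

\begin{ex}\label{ex:two}
Take $p=2$.
\begin{enumerate}
\item Let $f$ be the Rudin--Shapiro series. In the basis $f(z)$, $f(-z)$ we have $B=\left(\begin{smallmatrix}1&z\\1&-z\end{smallmatrix}\right)$, and $B/\sqrt2$ is unitary on $\T$. So $\chi(f)=\frac12\log2$ and, for every $c\in\C$,
$$N_\psi(r,c)=\Big(\frac12\int_\T\psi+o(1)\Big)\log\frac1{1-r}.$$
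\item Let $f=\sum z^{2^j}$ and $s_k=\sum_{j<k}z^{2^j}$. In the basis $1,f$, the row $\ell$ of $f-c$ satisfies $\ell B_k=(s_k-c,1)$. Both $\|\ell B_k\|$ and $\|B_k\|$ are comparable with $1+|s_k|$. The functions $s_k/\sqrt k$ have norm $1$ in $L^2$, and their real parts have a Gaussian limit law \cite{SZ47}. So $\int\log(1+|s_k|)\sim\frac12\log k$. By Theorems \ref{thm:compare} and \ref{thm:count} and Lemma \ref{lem:upper}(3), for every $c\in\C$,
$$N_\psi(r,c)=\Big(\frac12\int_\T\psi+o(1)\Big)\log\log\frac1{1-r}.$$
\end{enumerate}
\end{ex}

\subsection{Boundary values}

Let $F$ be a basis of a nonzero Mahler space. It defines a holomorphic map $[F]:\DD\to\mathbb P^{n-1}(\C)$. For $z\in\T$, let $L_F(z)\subset\C^n$ be the span of the nontangential cluster values of $[F]$ at $z$. This is a measurable family of nonzero subspaces. It is an invariant field, because $z\mapsto z^p$ is conformal on $\T$, and $A$ is continuous and invertible outside a finite set.

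\begin{lem}\label{lem:poles}
If $F$ has infinitely many poles, there is $\alpha\in\DD\setminus\{0\}$ such that all the $p^k$-th roots of $\alpha$, for all $k$, are poles of $F$.
\end{lem}

\begin{proof}
Take a pole $\alpha\neq0$ of $F$ whose modulus exceeds those of the poles of $A$ in $\DD$, and use $\phi(F)=AF$.
\end{proof}

\begin{thm}\label{thm:fatou}
For a Mahler function $f$, the following conditions are equivalent:
\begin{enumerate}
\item $f$ has finite nontangential limits on a subset of $\T$ of positive measure;
\item $\chi(f)<0$ and $f$ has finitely many poles;
\item $f$ is of bounded type.
\end{enumerate}
If they fail, then at almost every point of $\T$ the image under $f$ of every Stolz angle is dense in the sphere.
\end{thm}

\begin{proof}
We may assume that $f$ is irrational. Let $F$ be a basis of $\cM(f)+\C(z)$ whose first two entries are $1=\ell_1F$ and $f=\ell_2F$. The matrix $B$ has the form \eqref{eq:block}.

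Assume (1), and let $f^*(z)$ be the limit, defined on a set $X$ of positive measure. The row $\ell_2-f^*(z)\ell_1$ vanishes on $L_F(z)$ for $z\in X$. So both $\ell_1$ and $\ell_2$ vanish over $X$ on the invariant field $L_F\cap\ker\ell_1$. They therefore vanish on its hull. This hull is zero, since $1$ and $f$ generate the Mahler space. Hence $L_F$ is a line field not contained in $\ker\ell_1$. This means that $F$ has a finite nontangential limit $v(z)$ almost everywhere.

The roots in Lemma \ref{lem:poles} accumulate nontangentially at every point of $\T$. So $F$ has finitely many poles. If a rational row $\ell$ satisfies $\ell v=0$, then $\ell F=0$ by the Luzin--Privalov theorem. So the hull of $L_F$ is $\C(z)^n$. By Theorem \ref{thm:line}, $\lambda_1$ is simple and $v$ spans $\Vtop$. As $A_kv=\phi^k(v)$, Poincar\'e recurrence gives $\lambda_1=0$. Thus the exponents of $B'$ are negative, which proves (2).

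Assume (2) and write $\chi(f)=-3\varepsilon$. The lower blocks of $B_k$ are $\sum_{j<k}B'_j\,\phi^j(b)$ and $B'_k$. The function
$$U=\sum_{j\geq0}\big(\log\|B'_j\|+2\varepsilon j\big)^++\sum_{j\geq0}\big(\log\|\phi^j(b)\|-\varepsilon j\big)^+$$
is integrable on $\T$. For the first sum, this follows from Lemma \ref{lem:upper}(2) and the Cauchy--Schwarz inequality. For the second, it follows from $\log^+\|b\|\in L^2$. We have $\|B'_j\phi^j(b)\|\leq e^{U-\varepsilon j}$, hence $\log\|B_k\|\leq U+C$ for all $k$. By Theorem \ref{thm:compare}, $\int_\T\log^+|f(rz)|$ is bounded. This gives (3).

The implication from (3) to (1) and the last assertion follow from Theorem \ref{thm:classical}.
\end{proof}

\subsection{Exceptional values}

Let $\Gamma$ be the group of roots of unity whose order divides a power of $p$. It is divisible and dense in $\T$. For $\zeta\in\Gamma$, put $h_\zeta(z)=h(\zeta z)$. If $\zeta^{p^k}=1$, then $F(\zeta z)=B_k(\zeta z)A_k(z)F(z)$. So $\Gamma$ acts semilinearly on every Mahler space.

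\begin{lem}\label{lem:rotations}
Let $g\neq0$ be a Mahler function and let $\cN\subset\cM(g)$ be the span of the $g_\zeta$, $\zeta\in\Gamma$. For any open arc $J$, the $g_\zeta$ with $\zeta\in J\cap\Gamma$ do not lie in a finite union of proper subspaces of $\cN$. In particular, the functions $\phi^i(g_\zeta)$, with $\zeta\in J\cap\Gamma$ and $0\leq i<\dim\cM(g)$, span $\cM(g)$.
\end{lem}

\begin{proof}
Finitely many translates of $J\cap\Gamma$ cover $\Gamma$, so it suffices to treat the full orbit of $g$. By noetherianity, there is a smallest finite union of subspaces which contains this orbit. Its maximal subspaces are permuted by $\Gamma$. A divisible group acts trivially on a finite set. So a maximal subspace which contains $g$ contains the whole orbit, and it equals $\cN$.
\end{proof}

The next lemma is the main step. It says that functions with few zeros and poles have only finitely many possible sizes.

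\begin{lem}\label{lem:sizes}
Let $J\subset\T$ be open, and let $\psi\geq0$ be a nonzero $C^2$ function supported in $J$. Let $\cU$ be a set of nonzero functions which spans a nonzero Mahler space. Assume that the zeros and poles of each $h\in\cU$ are Blaschke over $J$. Then there are $h_1,\dots,h_d\in\cU$ such that each $h\in\cU$ satisfies, for some $i$,
\begin{equation}\label{eq:samesize}
\int_\T\psi(z)\,\Big|\log\Big|\frac{h(rz)}{h_i(rz)}\Big|\Big|=O(1)\qquad(r\to1).
\end{equation}
\end{lem}

\begin{proof}
Let $F$ be a basis of the Mahler space, and write $h=\ell_hF$. By Theorems \ref{thm:compare} and \ref{thm:count}, each $h\in\cU$ satisfies
\begin{equation}\label{eq:meanzero}
\int_\T\psi\log\|\ell_hB_k\|=O(1)
\end{equation}
and $\lambda(h)=0$. The same theorems show that $\ell_hB_k$ has growth rate $0$ almost everywhere. As $\cU$ spans, it follows that $\lambda_1=0$ and that each $\ell_h$ is nonzero on $\Vtop$ almost everywhere.

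Let $d=\dim\Vtop$. The top exponent of $\wedge^dB$ is $0$ and is simple, with top line $\wedge^d\Vtop$. Call $(h_1,\dots,h_d)\in\cU^d$ a \emph{frame} if $\eta=\ell_{h_1}\wedge\cdots\wedge\ell_{h_d}$ is nonzero on $\wedge^d\Vtop$ over a set of positive measure. Frames exist since $\cU$ spans. For a frame, Hadamard's inequality gives
$$Y_k:=\sum_{i=1}^d\log\|\ell_{h_i}B_k\|-\log\|\eta\cdot\wedge^dB_k\|\geq0.$$
By Proposition \ref{prop:gap}, $\log\|\eta\cdot\wedge^dB_k\|=\log\|\wedge^dB_k\|+O_{L^1}(1)$. We have $\int\log\|\wedge^dB_k\|\geq0$, so Lemma \ref{lem:upper}(3) gives $\int\psi\log\|\wedge^dB_k\|\geq-C$. With \eqref{eq:meanzero}, this shows that $\int\psi Y_k$ is bounded above. Since $Y_k\geq0$, we obtain
$$\psi\sum_{i=1}^d\log\|\ell_{h_i}B_k\|=\psi\log\|\wedge^dB_k\|+O_{L^1}(1).$$
The main term on the right does not depend on the frame.

Fix a frame and let $h\in\cU$. Since $\ell_h$ is nonzero on $\Vtop$ almost everywhere, we get another frame by replacing a suitable $h_i$ with $h$. We subtract the two relations and apply Theorem \ref{thm:compare}.
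\end{proof}

\begin{prop}\label{prop:fewzeros}
Let $g\neq0$ be a Mahler function with finitely many poles, whose zeros are Blaschke over some open arc. Then $\phi^m(g)/g$ is of bounded type for some $m\geq1$.
\end{prop}

\begin{proof}
We first show that the zeros of $g$ are Blaschke over $\T$. Let $J_0$ be an open arc whose closure lies in the given one. Let $\cU$ be the set of the $\phi^i(g_\zeta)$ with $\zeta\in J_0\cap\Gamma$ and $0\leq i<\dim\cM(g)$. It spans $\cM(g)$ by Lemma \ref{lem:rotations}. There is an arc $J$ around $1$ over which the zeros of every element of $\cU$ are Blaschke. Choose a finite subgroup $\Gamma_0\subset\Gamma$ and a smooth $\psi\geq0$, supported in $J$, with $\sum_{\zeta\in\Gamma_0}\psi_\zeta=1$.

Lemma \ref{lem:sizes} divides the $g_\zeta$, $\zeta\in J_0\cap\Gamma$, into finitely many classes, according to the index $i$ in \eqref{eq:samesize}. By Lemma \ref{lem:rotations}, one class contains a basis $\Phi$ of $\cN$, which we view as a vector. By \eqref{eq:samesize} and Theorem \ref{thm:count},
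$$\int_\T\psi(z)\log\|\Phi(rz)\|=\int_\T\psi(z)\log|h_i(rz)|+O(1)=O(1).$$
For $\zeta\in\Gamma_0$, the vector $\Phi_\zeta$ is another basis of $\cN$. So $\log\|\Phi_\zeta(rz)\|=\log\|\Phi(rz)\|+O_{L^1}(1)$, and the last estimate holds with each $\psi_\zeta$ in place of $\psi$. Summing, we get $\int_\T\log\|\Phi(rz)\|=O(1)$. Since $g\in\cN$, the integrals $\int_\T\log|g(rz)|$ are bounded above. Our claim follows from Jensen's formula.

We may now apply Lemma \ref{lem:sizes} with $J=\T$, $\psi=1$ and $\cU=\{\phi^j(g):j\geq0\}$. There are $j\geq0$ and $m\geq1$ such that $\phi^j(g)$ and $\phi^{j+m}(g)$ have the same index. Hence $a=\phi^m(g)/g$ satisfies $\log|a(rz)|=O_{L^1}(1)$. Its poles are Blaschke over $\T$, so it is of bounded type.
\end{proof}

\begin{defin}
A number $c\in\C$ is an \emph{exceptional value} of a nonconstant function $f$ if the zeros of $f-c$ are Blaschke over some open arc.
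\end{defin}

A value which is not exceptional is taken infinitely often in every neighbourhood of every point of $\T$.

\begin{thm}\label{thm:picard}
A Mahler function which is not of bounded type has at most one exceptional value.
\end{thm}

\begin{proof}
Let $f$ be such a function. Suppose first that $f$ has infinitely many poles. Let $\psi\geq0$ be a nonzero smooth function, and let $J_0$ be an open arc on whose closure $\psi>0$. By Lemma \ref{lem:rotations}, $\cM(f)$ has a basis made of functions $f(\zeta z^{p^i})$ with $\zeta\in J_0$. We apply Lemma \ref{lem:poles} to this basis and keep the roots of $\alpha$ whose argument is small. For all large $k$, we find at least $p^k/C$ poles $a$ of $f$ such that
$$p^{-k}/C\leq1-|a|\leq Cp^{-k},\qquad\psi(a/|a|)\geq1/C.$$
Hence $N_\psi(r,\infty)\geq k(r)/C$ for $r$ close to $1$. By Theorem \ref{thm:count}, $N_\psi(r,c)$ is unbounded whenever $\lambda(f-c)\geq0$. By Lemma \ref{lem:shift}, this holds for all $c$ but at most one.

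Suppose now that $f$ has finitely many poles and two exceptional values $c\neq c'$. If $\phi^m(g)/g$ is of bounded type, the same is true for all multiples of $m$. So Proposition \ref{prop:fewzeros} gives $m\geq1$ and functions $a,a'$ of bounded type with
$$\phi^m(f)-c=a(f-c),\qquad\phi^m(f)-c'=a'(f-c').$$
Subtracting gives $(a-a')f=c'-c+ac-a'c'$. If $a\neq a'$, then $f$ is of bounded type. If $a=a'$, then $a=1$, so $\phi^m(f)=f$ and $f$ is constant. Both cases are excluded.
\end{proof}

\subsection{Series with integer coefficients}

For $0\leq j<p$, the Cartier operator $\mathcal C_j$ sends $\sum a_iz^i$ to $\sum a_{pi+j}z^i$. It satisfies
$$h=\sum_{j=0}^{p-1}z^j\phi(\mathcal C_jh),\qquad\mathcal C_j(a\,\phi(h))=\mathcal C_j(a)\,h.$$
A series $f\in\Z[[z]]$ is \emph{$p$-regular} if it lies in a finitely generated $\Z$-module which is stable under the $\mathcal C_j$. The generating series of a $p$-automatic sequence of integers is $p$-regular. A $p$-regular series is a Mahler function, holomorphic on $\DD$ \cite{AS92,Bec94}.

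\begin{lem}\label{lem:det}
If $f\in\Z[[z]]$ is $p$-regular, the sum of the exponents of $\cM(f)+\C(z)$ is nonnegative.
\end{lem}

\begin{proof}
Let $\cM_\Q$ be the $\Q(z)$-span of $1$ and the $\phi^i(f)$. A basis of $\cM_\Q$ is also a basis of $\cM(f)+\C(z)$. The space $\cM_\Q$ is spanned by $\phi(\cM_\Q)$, so it is stable under the $\mathcal C_j$. Let $\mathcal R\subset\cM_\Q$ be the $\Z[z]$-module generated by $1$, $f$ and their iterated images under the $\mathcal C_j$. It is finitely generated, and $\mathcal R\subset\Z[z]\,\phi(\mathcal R)$. Comparing dimensions, we see that its $\Q(z)$-span is stable under $\phi$. So this span is $\cM_\Q$.

In a basis of the free $\Q[z]$-module $\Q\mathcal R$, the matrix $B$ has entries in $\Q[z]$. Let $l$ be a prime number and let $\mathcal O$ be the localization of $\Z[z]$ at the ideal $(l)$. It is the ring of the $l$-adic Gauss valuation. In a basis of the free $\mathcal O$-module $\mathcal O\mathcal R$, the matrix becomes $TB\phi(T)^{-1}$ for some $T\in\GL_n(\Q(z))$, and it has entries in $\mathcal O$. The Gauss valuation is invariant under $\phi$, so $\det B\in\mathcal O$. As $l$ is arbitrary, $\det B$ is a nonzero element of $\Z[z]$. Therefore $\int_\T\log|\det B|\geq0$.
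\end{proof}

\begin{thm}\label{thm:integer}
Let $f$ be an irrational Mahler function whose Laurent series at $0$ has integer coefficients. Then the conditions of Theorem \ref{thm:fatou} fail, and $f$ has at most one exceptional value. If moreover $f$ is $p$-regular and $c$ is exceptional, there are $m\geq1$ and $a\in\C(z)$ such that
$$f\big(z^{p^m}\big)-c=a(z)\big(f(z)-c\big).$$
\end{thm}

\begin{proof}
By Cantor's theorem, $f$ is not of bounded type. Theorems \ref{thm:fatou} and \ref{thm:picard} give the first assertion.

Let $f$ be $p$-regular, let $c$ be exceptional and put $g=f-c$. By Theorem \ref{thm:count}, $\lambda(g)=0$. So all the exponents of $\cM(g)+\C(z)$ are at most $0$. By Lemma \ref{lem:det}, they all vanish. Let $F$ be a basis of $\cM(g)$. By Corollary \ref{cor:equal}, the cluster field $L_F$ is a nonzero subsystem $W$.

Write $g=\ell F$. Since $g$ generates $\cM(g)$, there is a rational vector $y\in W$ with $\ell y\neq0$. By Proposition \ref{prop:fewzeros}, some quotient $a=\phi^m(g)/g$ is of bounded type. It has nontangential limits $a^*(z)$ almost everywhere. If $\phi^m(g)=\ell'F$, the row $\ell'(z)-a^*(z)\ell(z)$ vanishes on $L_F(z)=W(z)$. Hence $a^*=\ell'y/\ell y$ almost everywhere. By the Luzin--Privalov theorem, $a$ is this rational function.
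\end{proof}

\appendix

\section{Results from Ergodic Theory and Function Theory}\label{sec:appendix}

\subsection{Ergodic theory and martingales}

The first statement is a special case of the operator Oseledets theorem of \cite{GTQ14}.

\begin{thm}\label{thm:met}
Let $K_k$ be a cocycle over an invertible ergodic transformation of a Lebesgue probability space. Assume that its generator takes finitely many values, which are compact operators on a separable Hilbert space, and that $\mu=\lim\frac1k\int\log\|K_k\|>-\infty$. Then the Hilbert space has a measurable equivariant splitting $H_+\oplus H_-$, with $H_-$ closed and $H_+$ of finite positive dimension. Vectors outside $H_-$ have growth rate $\mu$, and vectors in $H_-$ have a smaller growth rate. The two projections are tempered: their norms grow subexponentially along almost every orbit.
\end{thm}

\begin{thm}[Ledrappier \cite{Led86}, see also {\cite[Chapter 7]{Via14}}]\label{thm:led}
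Let $\tau$ be a measure preserving transformation, not necessarily invertible, of a Lebesgue probability space $\Omega$. Let $K:\Omega\to\GL_d(\C)$ be measurable, with $\log\|K^{\pm1}\|$ integrable and all Lyapunov exponents equal. Let $\nu$ be a probability measure on $\Omega\times\mathbb P^{d-1}(\C)$ which projects to the given measure and is invariant under the projective cocycle. Then its conditional measures satisfy $\nu_{\tau\omega}=K(\omega)_*\nu_\omega$ almost everywhere.
\end{thm}

This theorem is usually stated for real matrices. The complex case follows by replacing each complex line with the uniform measure on the real lines that it contains.

\begin{thm}[Burkholder \cite{Bur73}]\label{thm:burk}
Let $s\geq2$. If $X_1,\dots,X_k$ are martingale differences, then $\|X_1+\cdots+X_k\|_{L^s}\leq C(s)\sqrt k\,\max_i\|X_i\|_{L^s}$.
\end{thm}

\subsection{Meromorphic functions on the disk}

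For the first three statements below, see \cite{Nev70,CL66}. The fourth is proved in \cite{Can63}.

\begin{thm}\label{thm:classical}
Let $f$ be meromorphic on $\DD$.
\begin{enumerate}
\item \emph{(Nevanlinna)} The function $f$ is of bounded type if and only if its poles are Blaschke over $\T$ and $\int_\T\log^+|f(rz)|$ is bounded as $r\to1$. It then has finite nontangential limits almost everywhere.
\item \emph{(Luzin--Privalov)} If $f$ has nontangential limit $0$ on a set of positive measure, then $f=0$.
\item \emph{(Plessner)} At almost every point of $\T$, either $f$ has a finite nontangential limit, or the image of every Stolz angle is dense in the sphere.
\item \emph{(Cantor)} If $f$ is of bounded type and its Laurent series at $0$ has integer coefficients, then $f$ is rational.
\end{enumerate}
\end{thm}

\begin{thebibliography}{BGM19}

\bibitem[AS92]{AS92} J.-P. Allouche and J. Shallit. The ring of $k$-regular sequences. \emph{Theoret. Comput. Sci.}, 98, 1992.

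\bibitem[AV10]{AV10} A. Avila and M. Viana. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.}, 181, 2010.

\bibitem[BC17]{BC17} J. P. Bell and M. Coons. Transcendence tests for Mahler functions. \emph{Proc. Amer. Math. Soc.}, 145, 2017.

\bibitem[BCR13]{BCR13} J. P. Bell, M. Coons and E. Rowland. The rational-transcendental dichotomy of Mahler functions. \emph{J. Integer Seq.}, 16, 2013.

\bibitem[Bec94]{Bec94} P.-G. Becker. $k$-regular power series and Mahler-type functional equations. \emph{J. Number Theory}, 49, 1994.

\bibitem[BGM19]{BGM19} M. Baake, F. G\"ahler and N. Ma\~nibo. Renormalisation of pair correlation measures for primitive inflation rules and absence of absolutely continuous diffraction. \emph{Comm. Math. Phys.}, 370, 2019.

\bibitem[BQ16]{BQ16} Y. Benoist and J.-F. Quint. \emph{Random Walks on Reductive Groups}. Springer, 2016.

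\bibitem[BS20]{BS20} A. I. Bufetov and B. Solomyak. A spectral cocycle for substitution systems and translation flows. \emph{J. Anal. Math.}, 141, 2020.

\bibitem[Bur73]{Bur73} D. L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.}, 1, 1973.

\bibitem[Can63]{Can63} D. G. Cantor. Power series with integral coefficients. \emph{Bull. Amer. Math. Soc.}, 69:362--366, 1963.

\bibitem[CL66]{CL66} E. F. Collingwood and A. J. Lohwater. \emph{The Theory of Cluster Sets}. Cambridge University Press, 1966.

\bibitem[D'A23]{DAd23} M. D'Addezio. Parabolicity conjecture of $F$-isocrystals. \emph{Ann. of Math.}, 198, 2023.

\bibitem[DD17]{DD17} B. Deroin and R. Dujardin. Complex projective structures: Lyapunov exponent, degree, and harmonic dimension. \emph{Duke Math. J.}, 166, 2017.

\bibitem[DF88]{DF88} H. Donnelly and C. Fefferman. Nodal sets of eigenfunctions on Riemannian manifolds. \emph{Invent. Math.}, 93, 1988.

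\bibitem[Dum93]{Dum93} P. Dumas. \emph{R\'ecurrences mahl\'eriennes, suites automatiques, \'etudes asymptotiques}. PhD thesis, Universit\'e Bordeaux 1, 1993.

\bibitem[EFW18]{EFW18} A. Eskin, S. Filip and A. Wright. The algebraic hull of the Kontsevich--Zorich cocycle. \emph{Ann. of Math.}, 188, 2018.

\bibitem[Fuc67]{Fuc67} W. H. J. Fuchs. On the zeros of power series with Hadamard gaps. \emph{Nagoya Math. J.}, 29, 1967.

\bibitem[GTQ14]{GTQ14} C. Gonz\'alez-Tokman and A. Quas. A semi-invertible operator Oseledets theorem. \emph{Ergodic Theory Dynam. Systems}, 34, 2014.

\bibitem[KS13]{KS13} B. Kalinin and V. Sadovskaya. Cocycles with one exponent over partially hyperbolic systems. \emph{Geom. Dedicata}, 167, 2013.

\bibitem[Led86]{Led86} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186. Springer, 1986.

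\bibitem[Mur81]{Mur81} T. Murai. The value-distribution of lacunary series and a conjecture of Paley. \emph{Ann. Inst. Fourier}, 31, 1981.

\bibitem[Nev70]{Nev70} R. Nevanlinna. \emph{Analytic Functions}. Springer, 1970.

\bibitem[Pou20]{Pou20} M. Poulet. A density theorem for the difference Galois groups of regular singular Mahler equations. arXiv preprint, December 2020.

\bibitem[PR]{PR} M. Poulet and T. Rivoal. Radial behavior of Mahler functions. \emph{Int. J. Number Theory}.

\bibitem[Ran92]{Ran92} B. Rand\'e. \emph{\'Equations fonctionnelles de Mahler et applications aux suites $p$-r\'eguli\`eres}. PhD thesis, Universit\'e Bordeaux 1, 1992.

\bibitem[SZ47]{SZ47} R. Salem and A. Zygmund. On lacunary trigonometric series. \emph{Proc. Nat. Acad. Sci. U.S.A.}, 33, 1947.

\bibitem[Tsu23]{Tsu23} N. Tsuzuki. Minimal slope conjecture of $F$-isocrystals. \emph{Invent. Math.}, 231, 2023.

\bibitem[Via14]{Via14} M. Viana. \emph{Lectures on Lyapunov Exponents}. Cambridge University Press, 2014.

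\bibitem[Zan20]{Zan20} U. Zannier. A note on the zeroes of the Fredholm series. With an appendix by F. Veneziano. arXiv:2006.11922, 2020.

\end{thebibliography}

\end{document}
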